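\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\qed}{\hfill$\Box$\vskip 2ex}
\newcommand{\maps}{\colon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Cob}{\mathbf{Cob}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\begin{center}
{\bf Exotic 4-Manifolds that No\\
Topological Quantum Field Theory Can Distinguish}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct infinitely many closed oriented 4-manifolds that are
homeomorphic, are told apart by their Seiberg-Witten invariants, and
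yet have the same partition function in every TQFT satisfying Atiyah's
axioms. The theories need not be unitary or semisimple, the ground field
is arbitrary, and the state spaces may be graded. Thus Seiberg-Witten
theory cannot be recovered from TQFTs, even if one uses all of them at
once and knows the homeomorphism type. The phenomenon does not require a
fundamental group that is short of finite quotients: we also construct
arbitrarily large finite families of smooth structures that no TQFT can
distinguish, on manifolds with fundamental group $\Z^3 \rtimes \Z$.
\end{abstract}

\section{Introduction}

Donaldson theory was one of the examples that inspired Atiyah's axioms
\cite{Atiyah} for a topological quantum field theory (TQFT), but its
relation to these axioms has always been uncertain. When Baez \cite{Baez}
showed that 4-dimensional $BF$ theory with cosmological term satisfies
them, with an exponential of the signature as its partition function, he
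began by asking whether Donaldson theory should be expected to do the
same. There are two questions here. The first is whether some TQFT
detects some exotic smooth structure. The second is whether TQFTs, taken
all together, can do the work of gauge theory: if gauge theory tells two
smooth structures apart, must some TQFT tell them apart?

Here we show that the answer to the second question is no, for gauge
theory in its Seiberg-Witten form. We construct closed oriented smooth
4-manifolds $X_0, X_1, X_2, \dots$, all homeomorphic. Each has a
homology class $t \in H_1(X_n;\Z)$ that is singled out, up to sign, by the
fundamental group. The greatest common divisor of the Seiberg-Witten
invariants of $X_n$, evaluated on $t$, equals $n$, so no two of these
manifolds are diffeomorphic. Nonetheless
\[ Z(X_0) = Z(X_1) = Z(X_2) = \cdots \]
for every 4-dimensional TQFT $Z$. This is Theorem~\ref{infinite}. The
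only properties of $Z$ that we use are the gluing law and the
finite-dimensionality of its state spaces.

The fundamental group of the $X_n$ is not residually finite, and one
might suspect that this is the whole story. It is not. In
Theorem~\ref{polycyclic} we find arbitrarily large finite sets of smooth
structures that no TQFT can distinguish, on a manifold whose
fundamental group is polycyclic, and so linear and residually finite.
These are told apart by the Seiberg-Witten invariants of their finite
covers.

Earlier limitations on the ability of 4-dimensional TQFTs to see smooth
structure all concern special classes of theories. Freedman, Kitaev,
Nayak, Slingerland, Walker and Wang \cite{FKNSWW} showed that unitary
theories do not distinguish $s$-cobordant manifolds. Reutter
\cite{Reutter} showed that semisimple theories, which include the
Crane-Yetter theories, depend only on the stable diffeomorphism class.
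By a theorem of Gompf \cite{Gompf1} they therefore do not distinguish
homeomorphic closed oriented 4-manifolds. Reutter and Schommer-Pries
\cite{RSP} proved a converse for finite fundamental groups, and noted
that semisimple theories can detect exotic structures on nonorientable
manifolds; see also the state sum of H\"ohn \cite{Hohn}, and the work of
Novey \cite{Novey} on homotopy types. The negative results of
\cite{FKNSWW,Reutter} say nothing about theories in which connected sum
with $S^2 \times S^2$ acts nilpotently. Since this operation kills the
Seiberg-Witten invariants, those are precisely the theories one would
hope to compare with gauge theory. As far as we know, ours are the first
smooth structures on a 4-manifold shown to be indistinguishable by all
TQFTs.

The proof combines a limitation of TQFTs with a strength of gauge theory.
The limitation is that when one cuts and reglues a manifold, a TQFT sees
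the gluing map only through finite quotients of the mapping class group.
This is a form of Mal'cev's theorem that finitely generated linear groups
are residually finite. Gripaios and Randal-Williams \cite{GRW} used this
idea to show that TQFTs do not detect the Milnor sphere in dimension 7,
and Funar \cite{Funar} used congruence quotients to find torus bundles
that the Reshetikhin-Turaev invariants do not distinguish. That a finite
gauge theory can miss the fundamental group of a 4-manifold was noted in
\cite{RSP}. The strength of gauge theory is that it can locate a loop. We
glue a fixed symplectic manifold to a manifold $P$ along a loop $\gamma$.
Topologically this is just a connected sum, and $\gamma$ is forgotten,
but the Seiberg-Witten invariants remember the homology class of $\gamma$.
It then remains to find loops that are equivalent in all the relevant
finite quotients without being equivalent. For this we use a version of
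the finitary Andrews-Curtis theorem of Borovik, Lubotzky and Myasnikov
\cite{BLM} in the first family, and the congruence subgroup property of
$\SL(3,\Z)$ in the second.

Our examples are not simply connected, and we do not settle the simply
connected case. We return to this in the Conclusions.

\section{TQFTs and Finite Quotients}

In this section we show that a TQFT can only see a family of regluings
through finite quotients, and that surgeries on circles form such a
family. Manifolds are smooth and oriented unless we say otherwise, and
closed 4-manifolds are connected.

Let $4\Cob$ be the category of closed oriented 3-manifolds and
diffeomorphism classes of oriented cobordisms. Let $k$ be a commutative
ring. By a {\it TQFT} we shall mean any functor $Z$ from $4\Cob$ to a
$k$-linear category whose hom-sets are finitely generated $k$-modules.
This is more general than Atiyah's definition. A symmetric monoidal
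functor to vector spaces or super vector spaces, over any field, has
finite-dimensional state spaces and so is an example. We shall never
need $Z$ to be monoidal.

Fix a TQFT $Z$ and a nonempty connected cobordism
$W \maps \Sigma \to \Sigma'$. For a closed 4-manifold $X$ put
\[ z(X) = Z(W \# X) . \]
This depends only on the oriented diffeomorphism type of $X$, and when
$W = S^4$ it is the partition function. We say that $X$ and $X'$ are
{\it indistinguishable} if $z(X) = z(X')$ for all choices of $k$, $Z$
and $W$.

Let $G$ be a group. We call a family $(X_g)_{g \in G}$ of closed
4-manifolds a {\it regluing family} if it arises as follows. There is a
closed 4-manifold $M$ with a compact proper submanifold $U$ of
codimension zero, and a finitely generated group $\Gamma$ with
homomorphisms
\[ \rho \maps \Gamma \to \pi_0 \Diff^+(\partial U), \qquad
   \pi \maps \Gamma \to G , \]
the second surjective, such that for all $h \in \Gamma$ there is an
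orientation-preserving diffeomorphism
\[ X_{\pi(h)} \cong (M - {\rm int}\, U) \cup_{\rho(h)} U . \]
We do not require $U$ to be connected.

\begin{theorem}\label{finite}
Let $(X_g)_{g \in G}$ be a regluing family, and suppose that $X_{g_1}$
and $X_{g_2}$ are not indistinguishable. Then there are a finite quotient
$\bar G$ of $G$ and a function $f$ on $\bar G$ such that
$f(\bar g_1) \ne f(\bar g_2)$, and such that for all $g \in G$ the value
$f(\bar g)$ depends only on the oriented diffeomorphism type of $X_g$.
\end{theorem}

Proof - Choose $k$, $Z$ and $W$ so that
$\delta = z(X_{g_1}) - z(X_{g_2})$ is nonzero. Form $W \# M$ away from
$U$, and write $Y = \partial U$. The finitely generated $k$-module
\[ V = \Hom(Z(\Sigma), Z(\Sigma \sqcup Y)) \]
carries a linear action of $\Gamma$, given by the mapping cylinders of
the $\rho(h)$. The cobordism $(\Sigma \times [0,1]) \sqcup U$ gives an
element $v \in V$. The complement of $U$ in $W \# M$ is a cobordism from
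$\Sigma \sqcup Y$ to $\Sigma'$, and composing with it gives a linear map
$\lambda \maps V \to \Hom(Z(\Sigma),Z(\Sigma'))$. By functoriality,
\[ z(X_{\pi(h)}) = \lambda(hv) . \]

Choose a finite generating set of $V$ containing $v$, and write matrices
for the action on it of finitely many generators of $\Gamma$ and their
inverses. The entries generate a finitely generated subring
$k_0 \subseteq k$. The $k_0$-span $V_0$ of the generating set is preserved
by $\Gamma$. So $L = \lambda(V_0)$ is a finitely generated $k_0$-module
containing every $z(X_g)$.

Let $\mathfrak m$ be a maximal ideal of $k_0$ containing the annihilator
of $\delta$. By Krull's intersection theorem, $\delta \notin IL$ for some
power $I$ of $\mathfrak m$. A field that is finitely generated as a ring
is finite, so $k_0/I$ is finite, and therefore so is $V_0/IV_0$. The kernel
$K$ of the action of $\Gamma$ on $V_0/IV_0$ thus has finite index, and
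$\lambda(hv) \bmod IL$ depends only on the coset $hK$. We may therefore
take $\bar G = G/\pi(K)$ and $f(\bar g) = z(X_g) \bmod IL$. \qed

To apply this to surgery on circles it is convenient to get rid of
framings. Call a closed 4-manifold $N$ {\it odd} if it contains an
embedded 2-sphere of odd self-intersection. In any 4-manifold, homotopic
links of circles are isotopic. In an odd one, the two framings of a circle
are also isotopic, since dragging an arc of the circle over the sphere
exchanges them; compare \cite[Section 5.2]{GS}. So if $N$ is odd and
$w_1, \dots, w_m \in \pi_1(N)$, there is a well-defined manifold
\[ N(w_1, \dots, w_m) \]
obtained by surgery on disjoint circles representing the $w_i$. It is
again odd. It is unchanged if we invert or conjugate one of the $w_i$. It
is also unchanged if we multiply $w_i$ by $w_j$ with $j \neq i$, since we
may do the surgery on $w_j$ first, after which $w_j$ is null-homotopic.
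These operations are the {\it Andrews-Curtis moves}.

\begin{lemma}\label{circles}
Let $N$ be odd, and let $F$ be a finitely generated free group with a
homomorphism to $\pi_1(N)$. Then the manifolds $N(w_1, \dots, w_m)$, for
$(w_1,\dots,w_m) \in F^m$, form a regluing family.
\end{lemma}

Proof - Embed in $N$ a wedge of circles $x_1, \dots, x_l, c_1, \dots, c_m$,
where the $x_j$ represent the images of a basis of $F$ and the $c_i$ bound
small discs. Let $H$ be a regular neighborhood of the wedge. It is a
4-ball with 1-handles attached. Let $U$ be the result of surgery on $H$
along disjoint copies of the $c_i$ in its interior, and let
$M = (N - {\rm int}\, H) \cup U$.

Sliding the handle $c_i$ over the handle $x_j$ gives an
orientation-preserving diffeomorphism $\sigma_{ij}$ of $H$. On $\pi_1(H)$
it sends $c_i$ to $c_i x_j$ and fixes the other generators. Let $\Gamma$
be the free group on the symbols $\sigma_{ij}$. It acts on $H$, and hence
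on $\partial H = \partial U$. An element $h \in \Gamma$ sends each $c_i$ to
$c_i w_i$ for some word $w_i$ in the $x_j$, and
$\pi(h) = (w_1, \dots, w_m)$ defines a surjective homomorphism
$\Gamma \to F^m$. Because $h$ extends over $H$, regluing $U$ by $h$ gives the
result of surgery on $N$ along the circles $h(c_i)$. These are homotopic
in $N$ to the $w_i$, so the result is $N(w_1,\dots,w_m)$. \qed

\section{Relation to Seiberg-Witten Theory}

We now describe an operation that uses a loop to change the smooth
structure of a manifold, and compute its effect on the Seiberg-Witten
invariants.

We need one fixed symplectic manifold $E$. Give $T^4 = \R^4/\Z^4$ the
symplectic form
\[ dx_1 \wedge dx_2 + dx_3 \wedge dx_4 + dx_1 \wedge dx_3 . \]
The tori $\{x_3 = x_4 = 0\}$ and $\{x_2 = 0,\ x_4 = 1/2\}$ are disjoint
and symplectic, with trivial normal bundles. Along each of them, form the
symplectic sum \cite{Gompf2} with a fiber of an elliptic K3 surface. Then
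blow up one point, and call the result $E$. Since the complement of a fiber
in the K3 surface is simply connected, the sums kill the first three
generators of $\pi_1(T^4)$, and $\pi_1(E) \cong \Z$. Let $e$ be an embedded
circle representing a generator. We have $\chi(E) = 49$ and
$\sigma(E) = -33$, so
\[ b_2^+(E) = 8, \qquad b_2^-(E) = 41 . \]
The exceptional sphere shows that $E$ is odd.

Given a closed 4-manifold $P$ and an embedded circle $\gamma \subset P$,
remove tubular neighborhoods $S^1 \times D^3$ of $\gamma$ and of $e$, and
glue the boundaries by the identity on $S^1$ and a reflection of $S^2$. We
call the result the {\it circle sum} $P \#_\gamma E$. Since $E$ is odd the
framings do not matter, so the circle sum depends only on the conjugacy
class of $\gamma$ in $\pi_1(P)$. Its fundamental group is $\pi_1(P)$, with
$e$ identified with $\gamma$. The evident cobordism from $P \sqcup E$ to
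the circle sum consists of a round handle $S^1 \times D^1 \times D^3$.
This splits into a 1-handle and a 2-handle, showing that
\begin{equation}
P \#_\gamma E \cong (P \# E)(\gamma e^{-1}) . \label{sum}
\end{equation}

\begin{lemma}\label{homeo}
For every $\gamma$, there is an orientation-preserving homeomorphism from
$P \#_\gamma E$ to $P \# S$, where
$S = 8\,\CP^2 \,\#\, 41\,\overline{\CP}{}^2$.
\end{lemma}

Proof - Hambleton and Teichner \cite{HT} showed that a closed oriented
4-manifold with fundamental group $\Z$ and $b_2 - |\sigma| \ge 6$ is
homeomorphic to the connected sum of $S^1 \times S^3$ and a simply
connected topological manifold. For $E$ we have $b_2 - |\sigma| = 16$. The
simply connected summand has the intersection form of $S$ and vanishing
Kirby-Siebenmann invariant, so by Freedman's classification \cite{FQ} it
is homeomorphic to $S$. We thus have a homeomorphism
$E \to (S^1 \times S^3) \# S$.

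A homeomorphism of smooth 4-manifolds can be isotoped to be a
diffeomorphism near a given smooth circle, by Quinn's straightening of 0-
and 1-handles \cite{Quinn}, \cite[Section 8.1]{FQ}. Do this near $e$. The
image of $e$ generates the fundamental group, so after composing with a
diffeomorphism we may assume that it is $S^1 \times \{{\rm pt}\}$. The
circle sum of $P$ with $(S^1 \times S^3) \# S$ along this circle is
$P \# S$. \qed

So topologically the loop $\gamma$ is forgotten. To see that smoothly it
is not, let us recall the Seiberg-Witten invariants \cite{Witten} of a
closed 4-manifold $X$ with $b_2^+ > 1$. The moduli space of a
spin${}^c$ structure $s$ has dimension
\[ d(s) = \tfrac14 \left( c_1(s)^2 - 2\chi(X) - 3\sigma(X) \right), \]
and it maps to the torus $\Pic(X) = H^1(X;\R)/H^1(X;\Z)$. We write
\[ \sw(X,s) \in H_{d(s)}(\Pic(X);\Z) = \Lambda^{d(s)} H^1(X;\Z) \]
for the image of its fundamental class. This is well defined up to sign,
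and is preserved by orientation-preserving diffeomorphisms. When
$d(s) = 0$ it is the usual integer. In general, its value on
$h_1 \wedge \cdots \wedge h_{d(s)}$ is the Seiberg-Witten invariant with
the classes $h_i \in H_1(X;\Z)$ inserted. We use four known facts.

\begin{enumerate}
\item[(a)] If $X$ is symplectic, its canonical spin${}^c$ structure has
$d(s) = 0$ and $\sw(X,s) = \pm 1$ \cite{Taubes}.

\item[(b)] If $X$ is a connected sum of two manifolds with $b_2^+ > 0$,
then $\sw(X,s) = 0$ for all $s$ \cite{Witten}.

\item[(c)] Suppose $b_2(P) = 0$. Then $d(s_P \# s) = b_1(P) + d(s)$ for
any spin${}^c$ structures $s_P$ on $P$ and $s$ on $X$. If $d(s) = 0$, then
\[ \sw(P \# X, s_P \# s) = \pm\, \sw(X,s) \, [\Pic(P)] , \]
where $[\Pic(P)]$ generates the top exterior power of $H^1(P;\Z)$. This is
the connected sum formula \cite{Bauer}; see also \cite{OS,Sung}.

\item[(d)] Let $X'$ be obtained from $X$ by surgery on a circle $c$ whose
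class in $H_1(X;\Z)/{\rm torsion}$ is primitive. Then $H^1(X';\Z)$ is the
annihilator of $c$ in $H^1(X;\Z)$. Spin${}^c$ structures $s$ on $X$
correspond bijectively to spin${}^c$ structures $s'$ on $X'$ that agree
with them away from $c$. We have $d(s') = d(s) - 1$ and
\[ \sw(X',s') = \pm\, \iota_c \, \sw(X,s) , \]
where $\iota_c$ is contraction with $c$. Indeed, Khandhawit, Lin and
Sasahira \cite[Corollary 1.7]{KLS} show that the Bauer-Furuta invariant
\cite{BF} of $X'$ is the restriction of that of $X$ to the subtorus
$\Pic(X') \subset \Pic(X)$, and this subtorus is Poincar\'e dual to $c$.
See also \cite{Qiu,Sung}.
\end{enumerate}

These determine the invariants of a circle sum. Formulas of this kind were
obtained by Sung \cite{Sung}; we derive the one we need. It applies not only
to $E$ but to its connected finite covers, which are also odd and
symplectic, with fundamental group $\Z$ and $b_2^+ > 1$.

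\begin{lemma}\label{swsum}
Let $E'$ be a connected finite cover of $E$, and form
$X = P \#_\gamma E'$ using a generator $e'$ of $\pi_1(E')$. Suppose
$b_2(P) = 0$ and $b_1(P) \geq 1$, and identify $H^1(X;\Z)$ with $H^1(P;\Z)$.
If $d(s) = b_1(P) - 1$, then $\sw(X,s)$ is an integer multiple of
\[ \iota_\gamma [\Pic(P)] , \]
and for some such $s$ the multiple is $\pm 1$.
\end{lemma}

Proof - As in (\ref{sum}), $X$ comes from $P \# E'$ by surgery on a circle
in the class $\gamma - e'$, which is primitive. By (c) and (d), a
spin${}^c$ structure $s$ of the given dimension corresponds to a pair
$(s_P, s_{E'})$ with $d(s_{E'}) = 0$, every such pair occurs, and
\[ \sw(X,s) = \pm\, \sw(E',s_{E'}) \; \iota_{\gamma - e'} [\Pic(P)] . \]
Classes in $H^1(P;\Z)$ vanish on $e'$, so we may replace
$\iota_{\gamma - e'}$ by $\iota_\gamma$. The last assertion follows from
(a). \qed

\section{The Case $\pi_1 = \B * \Z$}

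Our infinite family is built from Baumslag's group \cite{Baumslag}
\[ \B = \langle a,t \mid r \rangle, \qquad
   r = b a b^{-1} a^{-2}, \qquad b = t a t^{-1} . \]
This is an HNN extension of $\langle a,b \mid bab^{-1} = a^2 \rangle$, so
$a \ne 1$ in $\B$. However, $a$ dies in every finite quotient. There $a$ and
$b$ have the same order $j$, so $2^j \equiv 1 \bmod j$, and looking at the
smallest prime factor of $j$ one sees that this forces $j = 1$.

Let $P$ be obtained from the connected sum of three copies of
$S^1 \times S^3$, with fundamental group free on $a,t,y$, by surgery on a
circle representing $r$, with either framing. Then
\[ \pi_1(P) = \B * \langle y \rangle . \]
The group $H_1(P;\Z)$ is free abelian on $t$ and $y$. Since
$\chi(P) = -2$, we have $b_2(P) = 0$. For $n \geq 0$ define
\[ X_n = P \,\#_{y^n t}\, E . \]

To show that no TQFT can tell these apart, we show that no TQFT can tell
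the relator $r$ from the relator $a$. We need the following fact about
finite groups. It is a variant of the finitary Andrews-Curtis theorem of
Borovik, Lubotzky and Myasnikov \cite{BLM}, and we include a proof of the
exact form we use.

\begin{lemma}\label{AC}
Let $Q$ be a finite group. Suppose that the pairs $(a_1,a_2)$ and
$(b_1,b_2)$ have the same normal closure $R$ in $Q$, and that
$a_i \equiv b_i$ modulo $[R,R]$. Then the pairs are related by
Andrews-Curtis moves.
\end{lemma}

Proof - Note first that the moves allow us to multiply either entry by any
element of the normal closure of the other. We use induction on the order
of $Q$. If $R$ is abelian the two pairs are equal, so suppose it is not.
Let $B_i$ be the normal closure of $b_i$.

We may assume that $[B_1,B_2] \ne 1$. For if $B_1$ and $B_2$ commute, one
of them, say $B_1$, is nonabelian. Then some conjugate of $b_1$ fails to
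commute with $b_1$, and hence with $b_2 b_1$. So it suffices to multiply the
second entry by the first in both pairs, which preserves the hypotheses.

Let $J$ be a minimal normal subgroup of $Q$ contained in $[B_1,B_2]$. Thus
$J$ lies in both $B_1$ and $B_2$. By induction the images of the two pairs in
$Q/J$ are related by moves. Lifting these moves and applying them to
$(a_1,a_2)$, we may assume that $a_i \in b_i J$. Let $A_i$ be the normal
closure of $a_i$, so that $A_1 A_2 = R$ and $A_i J = B_i$.

We claim that $J$ lies in $A_1$ or in $A_2$. If not, by minimality it meets
both trivially, so it commutes with both, and is central in $R$. But then
\[ J \subseteq [B_1,B_2] = [A_1 J, A_2 J] = [A_1,A_2] \subseteq A_1 , \]
a contradiction. Say $J \subseteq A_1$. Since $J \subseteq B_2$ we can move
from $(b_1,b_2)$ to $(a_1,b_2)$, and since $J \subseteq A_1$ we can move
from there to $(a_1,a_2)$. \qed

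Our main result is then:

\begin{theorem}\label{infinite}
The closed oriented 4-manifolds $X_0, X_1, X_2, \dots$ are related by
orientation-preserving homeomorphisms, and they are indistinguishable by
TQFTs. They are pairwise nondiffeomorphic, being distinguished by their
Seiberg-Witten invariants.
\end{theorem}

Proof - The first assertion is Lemma~\ref{homeo}.

For the second, let $N$ be the connected sum of $E$ with three copies of
$S^1 \times S^3$. It is odd, and its fundamental group is the free group
$F$ on $a,t,y,e$. Put $c = y^n t e^{-1}$. By (\ref{sum}),
\[ X_n \cong N(r,c) . \]
Compare this with $N(a^{-1},c)$. Surgery on $a^{-1}$ removes one summand
$S^1 \times S^3$. The circle $c$ runs exactly once through the summand
corresponding to $t$, so surgery on $c$ removes this one as well: in the
5-dimensional trace, a 2-handle cancels a 1-handle. Thus
\[ N(a^{-1},c) \cong E \# (S^1 \times S^3) , \]
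which is independent of $n$. It is therefore enough to show that $N(r,c)$
and $N(a^{-1},c)$ are indistinguishable.

Suppose they are not. By Lemma~\ref{circles} and Theorem~\ref{finite}, there
is a function $f$ on a finite quotient of $F \times F$ that separates
$(r,c)$ from $(a^{-1},c)$, and whose value on the image of $(w_1,w_2)$
depends only on the oriented diffeomorphism type of $N(w_1,w_2)$. Enlarging
the quotient, we may take it to be $Q \times Q$ with $Q$ a finite quotient
of $F$. Andrews-Curtis moves in $Q$ lift to $F$, where they do not change
$N(w_1,w_2)$. So $f$ is invariant under these moves.

Now $r$ lies in the normal closure of $a$. In $Q$ the converse also holds,
since $a$ dies in every finite group in which $r = 1$. So $(r,c)$ and
$(a^{-1},c)$ have the same normal closure $R$ in $Q$. Moreover
\[ r = (bab^{-1}a^{-1})\, a^{-1} \]
with $a,b \in R$, so $r \equiv a^{-1}$ modulo $[R,R]$. By Lemma~\ref{AC}
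the two pairs are related by moves in $Q$. Hence $f$ takes the same value on
them, which is a contradiction.

It remains to tell the $X_n$ apart. We first check that the class
$t \in H_1(X_n;\Z)$ is determined up to sign by the fundamental group. The
group $\B$ is not residually finite, so it is not cyclic. Nor is it a
nontrivial free product, since by Grushko's theorem both factors would be
cyclic, and a free product of cyclic groups is residually finite. By
Kurosh's theorem, any automorphism of $\B * \langle y \rangle$ therefore
carries $\B$ into a conjugate of $\B$. The image of $\B$ in homology is
$\Z t$. Applying this to an automorphism and its inverse, we see that every
automorphism sends $t$ to $\pm t$ in homology.

Let $t^*,y^*$ be the basis of $H^1(X_n;\Z)$ dual to $t,y$. By
Lemma~\ref{swsum}, the invariants $\sw(X_n,s)$ with $d(s) = 1$ are integer
multiples of
\[ \iota_{t + ny} \, (t^* \wedge y^*) = y^* - n t^* , \]
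and the multiple $\pm 1$ occurs. Evaluating on $t$, we obtain
\[ \gcd \, \{\, \langle \sw(X_n,s), t \rangle : d(s) = 1 \,\} = n , \]
with the convention that the greatest common divisor of zeros is zero. A
diffeomorphism $X_m \to X_n$ must preserve orientation, since both
manifolds have signature $-33$. It also preserves $\pm t$. Hence $m = n$.
\qed

\section{The Case $\pi_1 = \Z^3 \rtimes \Z$}

In the previous section, part of the fundamental group was invisible in
finite quotients. We now give examples where all of it is visible. The
source of these examples is the failure of a local-global principle for
conjugacy of integer matrices, which goes back to Stebe \cite{Stebe} and was
applied to 3-dimensional TQFTs by Funar \cite{Funar}.

For $A \in \SL(3,\Z)$ let $P_A$ be the mapping torus of the linear map $A$
on $T^3$. Its fundamental group is $\Z^3 \rtimes_A \Z$. It is generated by
loops $x_1,x_2,x_3$ in a fiber, together with the loop $t$ traced out by
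the origin, and $t v t^{-1} = Av$ for $v \in \Z^3$. Let $F$ be the free
group on $x_1,x_2,x_3,t,e$. It maps to $\pi_1(P_A \# E)$ for every $A$.

\begin{lemma}\label{bundles}
The manifolds $(P_A \# E)(w)$, for $(A,w) \in \SL(3,\Z) \times F$, form a
regluing family.
\end{lemma}

Proof - Choose finitely many generators of $\SL(3,\Z)$. Isotope each of
these linear maps of $T^3$, keeping the origin fixed, to a diffeomorphism
that is the identity near a small closed ball $D$ about the origin. Let
$\Gamma'$ be the free group on these diffeomorphisms. In $T^3 \times S^1$,
with $S^1 = \R/\Z$, let
\[ U' = (T^3 - {\rm int}\, D) \times [0,1/4] , \]
with corners rounded. The group $\Gamma'$ acts on $\partial U'$, by its given
action on one end and trivially elsewhere. Regluing $U'$ by
$h \in \Gamma'$ gives the mapping torus of $h$. If $A$ is the image of $h$ in
$\SL(3,\Z)$, then $h$ is isotopic to $A$ through diffeomorphisms fixing the
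origin. So this mapping torus is $P_A$, in a way that respects the loop
$t = \{0\} \times S^1$ and the loops $x_i$ in $T^3 \times \{1/2\}$.

These loops avoid $U'$. Form the connected sum with $E$ away from $U'$.
We can then carry out the construction in the proof of Lemma~\ref{circles},
with $m = 1$, so that the handlebody $H$ and the small disc are disjoint
from $U'$. This gives a submanifold $U$ and a group $\Gamma$. The two
regluings are independent, so $U' \sqcup U$ and $\Gamma' \times \Gamma$
exhibit the required family. \qed

Next we choose the matrix. Let $\theta$ be the real root of $x^3 - x - 1$,
and identify $\Z^3$ with the ring $\OO = \Z[\theta]$. The number $\theta$ is
a unit of norm 1. It is greater than 1, while its two complex conjugates
have absolute value less than 1. Let $p$ be one of the infinitely many
primes modulo which $x^3 - x - 1$ has three distinct roots. Then there are
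compatible ring isomorphisms
\[ \OO/p\OO \cong \F_p^3, \qquad \OO \otimes \Z_p \cong \Z_p^3 . \]
Let $A \in \SL(3,\Z)$ be multiplication by $\theta^{p-1}$. Thus
$A \equiv 1 \bmod p$, and no eigenvalue of $A$ is a root of unity. Any
connected finite cover of $P_A$ is a $T^3$-bundle over the circle whose
monodromy has the eigenvalues of a positive power of $A$. It therefore has
$b_1 = 1$, and since $\chi = 0$ it has $b_2 = 0$.

For any $A' \in \SL(3,\Z)$ and $v \in \OO$, define
\[ X(A',v) = P_{A'} \,\#_{v t^p}\, E . \]
There are two evident kinds of orientation-preserving diffeomorphisms among
these manifolds. A matrix $B \in \SL(3,\Z)$, applied to each fiber, gives
\begin{equation}
X(A,v) \cong X(BAB^{-1}, Bv) . \label{basis}
\end{equation}
Conjugating $v t^p$ by $w \in \OO$ replaces $v$ by $v + (1 - A^p)w$. So if we
put $\Delta = |\det(A^p - 1)|$, a positive multiple of $p$, then
\begin{equation}
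X(A,v) \cong X(A,v') \qquad \mbox{whenever } v \equiv v' \bmod \Delta .
\label{conj}
\end{equation}

Finally, let
\[ T = \{ (u_1,u_2,u_3) \in (\F_p^\times)^3 : u_1 u_2 u_3 = 1 \} . \]
For each $u \in T$, choose a lift to $\Z_p^3$ whose coordinates have
product 1. Extend it to an element $\hat u$ of
$\OO \otimes \widehat\Z$ that equals 1 at all other primes. Multiplication
by $\hat u$ has determinant 1 and commutes with $A$. Choose $v_u \in \OO$
with $v_u \equiv \hat u \bmod \Delta$, so that in particular
$v_u \equiv u \bmod p$, and set
\[ X_u = X(A,v_u) . \]

\begin{theorem}\label{polycyclic}
The closed oriented 4-manifolds $X_u$, for $u \in T$, have fundamental
group $\Z^3 \rtimes_A \Z$. They are related by orientation-preserving
homeomorphisms, and they are indistinguishable by TQFTs. They represent at
least $(p-1)/3$ diffeomorphism types.
\end{theorem}

Proof - The homeomorphisms come from Lemma~\ref{homeo}.

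We show that each $X_u$ is indistinguishable from $X(A,1)$, where 1 is the
unit of $\OO$. Suppose not. By (\ref{sum}), the manifolds $X(A',v)$ belong
to the family in Lemma~\ref{bundles}, with
$w = x_1^{v_1} x_2^{v_2} x_3^{v_3} t^p e^{-1}$, where $v_1, v_2, v_3$ are the
coordinates of $v$. Theorem~\ref{finite} then gives a function $f(A',v)$ that
factors through a finite quotient of $\SL(3,\Z) \times F$, depends only on
the oriented diffeomorphism type of $X(A',v)$, and has
\[ f(A,1) \ne f(A,v_u) . \]
Every subgroup of finite index in $\SL(3,\Z)$ contains a principal
congruence subgroup \cite{BLS,Mennicke}. So there is an integer $q > 0$,
independent of $v$, such that $f(A',v)$ depends on $A'$ only modulo $q$. We
may take $q$ to be a multiple of $\Delta$.

Reduction $\SL(3,\Z) \to \SL(3,\Z/q)$ is onto, so there is
$B \in \SL(3,\Z)$ congruent modulo $q$ to multiplication by $\hat u$. Then
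$BAB^{-1} \equiv A \bmod q$, and $B(1) \equiv v_u \bmod \Delta$. Using
(\ref{basis}), the choice of $q$, and (\ref{conj}) in turn, we find
\[ f(A,1) = f(BAB^{-1}, B(1)) = f(A,B(1)) = f(A,v_u) , \]
which is a contradiction.

To tell the manifolds apart we look at their $p$-fold covers. Fix $u$, and
write $\gamma = v_u t^p$. Since $A \equiv 1 \bmod p$,
\[ H_1(X_u;\F_p) = \F_p t \oplus \OO/p\OO , \]
and the class of $\gamma$ in this group is $u \in \OO/p\OO$. A nonzero class
$\phi \in H^1(X_u;\F_p)$ determines a connected $p$-fold cover
$\widetilde X$ of $X_u$, and a connected $p$-fold cover $\widetilde P$ of
$P_A$. Recall that $b_1(\widetilde P) = 1$ and $b_2(\widetilde P) = 0$. There
are two cases.

If $\phi(\gamma) \ne 0$, the preimage of $\gamma$ is a single circle
$\tilde\gamma$, and $\widetilde X = \widetilde P \#_{\tilde\gamma} E'$, where
$E'$ is the connected $p$-fold cover of $E$. The class of $\tilde\gamma$ is
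not torsion, since it maps to $p^2 t$ in $H_1(P_A;\Q)$. So the integer
$\iota_{\tilde\gamma}[\Pic(\widetilde P)]$ is nonzero, and by
Lemma~\ref{swsum} some $\sw(\widetilde X,s)$ is nonzero.

If $\phi(\gamma) = 0$, the preimage of $\gamma$ consists of $p$ circles
$\gamma_i$, and $\widetilde X$ is the circle sum of $\widetilde P$ with a copy
$E_i$ of $E$ along each. So $\widetilde X$ is obtained from
$\widetilde P \# E_1 \# \cdots \# E_p$ by surgery on circles in the classes
$\gamma_i - e_i$. These classes are part of a basis for homology modulo
torsion. By (b) and repeated use of (d), every $\sw(\widetilde X,s)$ is zero.

The oriented smooth manifold $X_u$ thus determines which classes $\phi$
vanish on $\gamma$. It therefore determines the line
$\F_p u \subset H_1(X_u;\F_p)$. A diffeomorphism $X_u \to X_{u'}$ preserves
orientation, since both have signature $-33$. So it induces an automorphism
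of $\OO \rtimes_A \Z$ taking the line $\F_p u$ to the line $\F_p u'$.

There are few such automorphisms. The subgroup $\OO$ is characteristic,
being the kernel of the map to homology modulo torsion. An automorphism
therefore restricts to a map $C \maps \OO \to \OO$ with
$CAC^{-1} = A^{\pm 1}$. The matrix $A$ has one eigenvalue outside the unit
circle and $A^{-1}$ has two, so the sign is positive. Since $\theta^{p-1}$
is irrational, it generates the cubic field $\Q(\theta)$. Hence $C$ is linear
over this field, and is multiplication by a unit of $\OO$. By Dirichlet's
theorem the units are $\pm \eta^j$, $j \in \Z$, for a single unit $\eta$.

It follows that if $X_u$ and $X_{u'}$ are diffeomorphic, then $u$ and $u'$
differ by a power of $\eta$ in the group $(\F_p^\times)^3/\F_p^\times$. In
this group $\eta$ has order at most $p-1$. The image of $T$ has at least
$(p-1)^2/3$ elements, since $T$ has $(p-1)^2$ elements and contains at most
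three scalars. So there are at least $(p-1)/3$ diffeomorphism types. \qed

\section{Conclusions}

We have found smooth structures on a closed oriented 4-manifold that gauge
theory distinguishes and that no TQFT does. The obstruction comes from the
two most basic of Atiyah's axioms, gluing and finiteness. It cannot be
removed by giving up unitarity or semisimplicity, by changing the ground
field, or by introducing a grading. Nor can it be removed by passing to
extended TQFTs, as long as the part of the theory that concerns closed
3-manifolds and their cobordisms is finite-dimensional, since that part is a
TQFT in our sense. A field theory whose partition function separates the
manifolds $X_n$ must give up finiteness or the gluing law, or else use
manifolds with extra structure, such as a map to the classifying space of an
infinite group.

It is worth being precise about what the TQFTs miss. The classes
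$y^* - nt^*$ are all related by automorphisms of the abelian group
$H^1(X_n;\Z)$. What changes with $n$ is their position relative to the
fundamental group. Seiberg-Witten theory produces an integral cohomology
class, which can be compared with all the other structure on the manifold,
while a TQFT can make this comparison only in finite quotients. Our
results thus do not say that a TQFT can never detect an exotic smooth
structure, or that particular numbers extracted from gauge theory cannot be
partition functions. We have also worked throughout with the
Seiberg-Witten invariants, and have not computed the Donaldson invariants of
our examples.

The main question left open is whether there are indistinguishable exotic
pairs that are simply connected, or have finite fundamental group.
Theorem~\ref{finite} applies to such manifolds as well. What is missing is a
way to tell them apart, since our method needs a loop of infinite order in
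homology. The exotic 4-spheres recently announced in \cite{OpenAI}, which are
reported to be detected by Khovanov homology, would be a natural place to
look. It would be very interesting to know whether any TQFT distinguishes
one of them from $S^4$.

\end{document}
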